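\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem*{Not}{Notation}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Poly}{Poly}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\begin{document}

\title{Homology of locally nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every countable simply connected complex, and more
generally every countable nilpotent complex, is the target of an
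acyclic map from the classifying space of a torsion-free locally
nilpotent group.  Thus for these spaces the Kan--Thurston theorem
holds with amenable groups.  The main step is a factorization theorem
for maps from free products to nilpotent spaces.  As an application
we realize arbitrary countable abelian groups in the homology and
$C^*$-algebra $K$-theory of amenable groups.
\end{abstract}

\keywords{locally nilpotent group, amenable group, Kan--Thurston
theorem, nilmanifold}

\subjclass{Primary: 20J05; Secondary: 20F19, 55P20}


\maketitle

\section{Introduction} \label{Sintro}

The subject of this paper is how far amenability restricts the
homology of a discrete group.  Recall that a map $f \colon Y \to X$
is \emph{acyclic} if its homotopy fibers have the integral homology
of a point.  Equivalently, $f$ induces an isomorphism on homology
with coefficients in $\Z[\pi_1X]$, or with coefficients in every
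local system on $X$ \cite{hausmannhusemoller}.  Kan and Thurston
\cite{kanthurston} proved that every connected complex $X$ is the
target of an acyclic map $BG \to X$.  The problem we consider is
whether $G$ can be taken to be amenable.  Since $\pi_1X$ is a
quotient of $G$, the basic case is the one in which $X$ is simply
connected.  A group is \emph{locally nilpotent} if its finitely
generated subgroups are nilpotent.  A connected space is
\emph{nilpotent} if its fundamental group is nilpotent and acts
nilpotently on the higher homotopy groups.  Our main result is

\begin{Thm} \label{T1}
Let $X$ be a countable nilpotent CW-complex.  Then there exist a
countable torsion-free locally nilpotent group $G$ and an acyclic map
$BG \to X$.
\end{Thm}

Locally nilpotent groups are amenable.  So in terms of the plus
construction, every countable simply connected complex is homotopy
equivalent to $BG^+$ for an amenable group $G$, and $BG$ can be taken
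to be a telescope of closed nilmanifolds.  In particular, for each
$n \ge 2$ there is an amenable group with the integral homology of
$S^n$.

The theorem of Kan and Thurston has been reproved and refined several
times; see \cite{bdh, hausmann, leary, maunder}.  These constructions
glue classifying spaces along subgroups, and the resulting
amalgamated products contain nonabelian free groups.  Amenable groups
were known to suffice for some special spaces.  The finitary
symmetric group gives a component of $\Omega^{\infty}S^{\infty}$
\cite{barrattpriddy}, the group $\mathrm{GL}(\F_q)$ gives the
$K$-theory of a finite field \cite{quillen}, and acyclic groups of
McLain type with prescribed center give the spaces $K(A,2)$
\cite{berrick}.  Recently Curda, Hua and Slutsky \cite{chs} embedded
every countable torsion-free amenable group in an acyclic group of
the same kind.  All the spaces arising here are infinite loop spaces,
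and we know of no published example of an amenable group with the
integral homology of $S^2$.  We have not seen the general problem
stated in print.  Theorem \ref{T1} leaves it open for nonnilpotent
spaces with amenable fundamental group, and for uncountable
complexes.

Our second result takes the place of amalgamation in the proof of
Theorem \ref{T1}.

\begin{Thm} \label{T2}
Let $\Gamma = H * F$, where $H$ is a finitely generated torsion-free
nilpotent group and $F$ is a finitely generated free group.  Then
every map from $B\Gamma$ to a nilpotent space factors up to homotopy
through $BP$ for some torsion-free nilpotent quotient $P$ of
$\Gamma$.
\end{Thm}

This is not hard when the target has only finitely many nonzero
homotopy groups.  In general one can still remove any single
obstruction by enlarging $P$.  However this raises the dimension of
$BP$ and creates new obstructions, and the difficulty is to make the
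process stop.

Section \ref{Srequired} contains the algebra we need.  In Section
\ref{ST1} we deduce Theorem \ref{T1} from Theorem \ref{T2}.  The
group $G$ is a direct limit of nilpotent subgroups of unrestricted
wreath products with $\Z^n$, and these are built from nilpotent
quotients of Kan's loop group, of the kind studied by Curtis
\cite{curtis}.  Theorem \ref{T2} is proved in Section \ref{ST2}, and
some consequences are given in Section \ref{Sapplication}.  The
appendix, Section \ref{Sappendix}, contains the step which makes the
obstruction theory stop.  It rests on the relation $\eta^4 = 0$ for
the Hopf map, and it is used in Section \ref{ST2}.

\section{Polynomial functions and other required results}
\label{Srequired}

We collect here some facts about nilpotent groups and their
cohomology.

\begin{Not}
A \emph{$\cT$-group} is a finitely generated torsion-free nilpotent
group.  Its classifying space is a closed nilmanifold, so its
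cohomology commutes with direct limits of coefficients.  A
\emph{cover} of a $\cT$-group $N$ is an epimorphism from a
$\cT$-group onto $N$; the fiber product of two covers is a cover.  A
module is \emph{nilpotent} if it is killed by a power of the
augmentation ideal, and \emph{locally nilpotent} if it is a union of
nilpotent submodules.  We use the functorial models for $EG$ and
$BG$, and we write $\Map$ and $\Map_*$ for spaces of free and pointed
maps.  A class \emph{dies} when it is sent to zero.
\end{Not}

\begin{Lem} \label{Lstandard}
\begin{enumerate}[\normalfont (i)]
\item Each Postnikov section of a nilpotent space is a finite tower
of principal fibrations with Eilenberg--Mac\,Lane fibers.
\item Each component of the space of maps from a finite complex to a
nilpotent space is nilpotent.  So is each component of a homotopy
pullback of nilpotent spaces.
\item A nilpotent group acts nilpotently on the homology and
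cohomology, with trivial coefficients, of each of its normal
subgroups.
\end{enumerate}
\end{Lem}
\begin{proof}
See \cite[chapter II]{hmr} and \cite[chapters 3, 4 and 6]{mayponto}.
\end{proof}

Malcev coordinates identify a $\cT$-group $N$ with the set $\Z^h$.
Multiplication, inversion and homomorphisms of $\cT$-groups are then
given by rational polynomials \cite{hall}.  Let $\cO(N)$ be the ring
of integer valued polynomial functions on $N$, with $N$ acting by
right translation.  It is free abelian, and it contains the constants
$\Z$ as a direct summand.  It is a locally nilpotent module, because
the regular representation of a unipotent algebraic group is locally
unipotent.  If $N = S \rtimes T$, then writing elements either as
$st$ or as $ts$ identifies $\cO(N)$ with $\cO(S) \otimes \cO(T)$.

\begin{Lem} \label{Lacyclic}
Let $N$ be a $\cT$-group, let $H$ be a retract of $N$, and let $A$ be
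a locally nilpotent $N$-module.  Then $H^i(H; \cO(N) \otimes A) = 0$
for $i > 0$, and evaluation at $1$ is an isomorphism
$H^0(N; \cO(N) \otimes A) \to A$.
\end{Lem}
\begin{proof}
By direct limits and exact sequences we may assume that $N$ acts
trivially on $A$.  If $N = S \rtimes H$, then $\cO(N) = \cO(S)
\otimes \cO(H)$ with $H$ acting on the second factor.  So it is
enough to treat $H = N \ne 1$.  Write $N = S \rtimes \langle t
\rangle$ with $t$ of infinite order, and write elements as $t^ns$.
By induction on the Hirsch length, $H^*(S; \cO(N) \otimes A)$ is
$\cO(\Z) \otimes A$ in degree zero and vanishes otherwise.  Here
$t-1$ acts as the difference operator, which is onto with kernel $A$.
\end{proof}

\begin{Lem} \label{Lexterior}
Let $Q = \Z^n$, let $V$ be a direct summand of the $Q$-module
$\cO(Q)^r$, and let $q \ge 1$.
\begin{enumerate}[\normalfont (i)]
\item $H^i(Q; k \otimes \ext^qV) = 0$ for $i > 0$ and every prime
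field $k$.
\item $H_i(Q; A \otimes \ext^qV) = 0$ for $i \le n-2$ and every
locally nilpotent $Q$-module $A$.
\end{enumerate}
\end{Lem}
\begin{proof}
We may assume that $V = \cO(Q)^r$.  Put $R = k \otimes \cO(Q)$ and
$U = k \otimes \ext^qV$.  Then $U$ is a module over the ring $R'$ of
symmetric tensors in $R^{\otimes q}$, compatibly with the action of
$Q$.  We claim that there is a $Q$-equivariant ring homomorphism
$R \to R'$.  If $k = \Q$, compose polynomials with the mean
$(x_1 + \dots + x_q)/q$.  If $k = \F_{\ell}$, then $R$ is the ring of
locally constant functions on $\Z_{\ell}^n$, where $\Z_{\ell}$ denotes
the $\ell$-adic integers.  Let $\ell^a$ be the exact power of $\ell$
dividing $q$.  For $s = x_1 + \dots + x_q$, let $\rho(s) \in \{0,
\dots, \ell^a - 1\}^n$ be the residue of $s$ modulo $\ell^a$.  The map
$(x_1, \dots, x_q) \mapsto (s - \rho(s))/q$ is continuous, symmetric
and equivariant, and composing with it proves the claim.

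We obtain an equivariant multiplication $\cO(Q) \otimes U \to U$,
which is split by $u \mapsto 1 \otimes u$.  So (i) follows from Lemma
\ref{Lacyclic}.

The module $\ext^qV$ is torsion-free.  By (i), the group $H^i(Q;
\ext^qV)$ is both torsion and torsion-free when $i \ge 2$, so it
vanishes.  Poincar\'e duality gives (ii) for $A = \Z$.  The general
case follows by universal coefficients, exact sequences and direct
limits.
\end{proof}

\begin{Not}
Let $\Gamma = H * F$ be as in Theorem \ref{T2}.  Let $\cC$ be the set
of quotients $P$ of $\Gamma$ which are $\cT$-groups and through which
the retraction $\Gamma \to H$ factors.  Thus $H$ is a retract of each
$P \in \cC$.  We call $P'$ \emph{deeper} than $P$ if $\Gamma \to P$
factors through $P'$.  This makes $\cC$ a directed set, and direct
limits over $P$ are taken over it.
\end{Not}

\begin{Lem} \label{Ltorsionfree}
Every homomorphism from $\Gamma$ to a nilpotent group factors through
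some $P \in \cC$.
\end{Lem}
\begin{proof}
The image $N$ has a central series with cyclic factors, and we use
induction on its length.  Let $C$ be the last nontrivial term, and
suppose that $\Gamma \to N/C$ factors through $P \in \cC$.  Replace
$N$ by the image of $\Gamma$ in $N \times P$, which is a central
extension of $P$ by a cyclic group.  If this is torsion-free, we are
done.  Otherwise the kernel is $\Z/q$ for some $q$.

By Lemma \ref{Lacyclic} the extension class dies in $H^2(P;
\cO(P)/q)$, so $N$ embeds in $(\cO(P)/q) \rtimes P$.  This is a
polynomial form of the wreath product embedding of
\cite{krasnerkaloujnine}.  The homomorphism from $\Gamma$ lifts to
$\cO(P) \rtimes P$.  Indeed it lifts on $F$ because $F$ is free, and
on $H$ because $H^2(H; \cO(P)) = 0$.  The image of the lift is a
$\cT$-group, since $\cO(P)$ is torsion-free and locally nilpotent.
\end{proof}

In particular a nilpotent $\Gamma$-module is a $P$-module for all
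sufficiently deep $P$.  The first part of the next lemma is the
nilpotent analogue of goodness in the sense of Serre, and it is
proved by his dimension shifting argument \cite[\S I.2.6]{serre}.

\begin{Lem} \label{Lgood}
Fix $N \in \cC$, and for $P$ deeper than $N$ let $K_P$ be the kernel
of $P \to N$.
\begin{enumerate}[\normalfont (i)]
\item $\varinjlim H^i(P;A) \cong H^i(\Gamma;A)$ for all $i$ and all
nilpotent $\Gamma$-modules $A$.
\item $\varinjlim H^i(K_P;A) = 0$ for $i \ge 2$ and all abelian
groups $A$.
\item Given $P$ and a cover $K' \to K_P$, there is a deeper $P'$ such
that $K_{P'} \to K_P$ lifts to $K'$.
\item Given $P$, there is a deeper $P'$ such that $H_1(K_{P'}) \to
H_1(K_P)$ kills the torsion subgroup.
\end{enumerate}
\end{Lem}
\begin{proof}
(i) This is clear for $i = 0$.  For $i = 1$ it follows from Lemma
\ref{Ltorsionfree}, because a cocycle is a homomorphism to a
nilpotent group $A \rtimes P$ and inflation is injective.

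Let $i \ge 2$, so that $H^i(\Gamma;A) = H^i(H;A)$.  By Lemma
\ref{Lacyclic}, any class on either side dies under an embedding of
$A$ in a nilpotent submodule $A'$ of some $\cO(P) \otimes A$.  It is
therefore the coboundary $\delta y$ of a class $y$ of degree $i-1$
with coefficients in $A'/A$.  Surjectivity follows by induction on
$i$.  If $\delta y$ is a class on the left which dies in $\Gamma$,
then the image of $y$ comes from $H^{i-1}(\Gamma;A')$.  By induction
$y$ comes from $\varinjlim H^{i-1}(P;A')$, so $\delta y = 0$.

(ii) By Lemmas \ref{Lstandard}(iii) and \ref{Lacyclic}, the
Hochschild--Serre spectral sequence gives a natural isomorphism
$H^i(P; \cO(N) \otimes A) \cong H^i(K_P;A)$.  By (i) the direct limit
is $H^i(\Gamma; \cO(N) \otimes A) = H^i(H; \cO(N) \otimes A)$, and
this is zero.

(iii) The cover is a composite of finitely many central extensions.
The obstruction to lifting through each of them dies by (ii).

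(iv) By (ii) we can kill the finitely generated group $H^2(K_P;\Z)$.
Then we also kill its subgroup $\Ext(H_1(K_P),\Z)$, which is the
Pontryagin dual of the torsion subgroup of $H_1(K_P)$.
\end{proof}

\begin{Not}
Suppose that a $\cT$-group $N$ has been fixed.  Then $B$ denotes a
finite simplicial complex homotopy equivalent to $BN$, with
$p$-skeleton $B^{(p)}$ and universal cover $\tilde B$.  If $P$ is any
group mapping onto $N$ with kernel $K$, put
\[
U_P = EP/K \quad\text{and}\quad B_P = \tilde B \times_N U_P.
\]
Thus $U_P$ is an $N$-space homotopy equivalent to $BK$, and $B_P$ is
a bundle over $B$ homotopy equivalent to $BP$.
\end{Not}

\section{Proof of Theorem \ref{T1}} \label{ST1}

Throughout this section we assume Theorem \ref{T2}.  For a simplicial
group $\Pi$, let $|B\Pi|$ be the realization of the simplicial space
$j \mapsto B\Pi_j$.  Let $\|B\Pi\|_n$ be the space obtained from the
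$B\Pi_j \times \Delta^j$ with $j \le n$ by making only the face
identifications.  The natural map $\|B\Pi\|_n \to |B\Pi|$ is
$n$-connected; cf.\ \cite[appendix A]{segal}.  So for $n \ge 2$ both
spaces have fundamental group $\pi_0\Pi$, and they have the same
homology in degrees less than $n$.

For a finitely generated group $\Gamma$, let $\Gamma^c$ be its
largest torsion-free nilpotent quotient of class at most $c$.  The
isolators of the terms of the lower central series give a functorial
central series of $\Gamma^c$ with finitely generated free abelian
factors.

\begin{Lem} \label{Lskeleton}
Let $\Gamma$ be a simplicial group such that each $\Gamma_j$ is the
free product of a $\cT$-group and a finitely generated free group.
Let $X$ be a nilpotent space and let $n \ge 0$.  Then every map
$\|B\Gamma\|_n \to X$ factors up to homotopy through $\|B\Gamma^c\|_n$
for all large $c$.
\end{Lem}
\begin{proof}
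Let $C^c_j$ be the mapping cylinder of $B\Gamma_j \to B\Gamma_j^c$.
We extend the map over $\|C^c\|_n$ by induction on $n$.  Suppose that
it has been extended over $\|C^c\|_{n-1}$.  Let $E$ be the component
of the pullback of
\[
C_n^c \longrightarrow \Map(\partial\Delta^n,X) \longleftarrow
\Map(\Delta^n,X)
\]
which contains the image of $B\Gamma_n$.  It is nilpotent by Lemma
\ref{Lstandard}(ii).  By Theorem \ref{T2}, the map $B\Gamma_n \to E$
extends over $C_n^{c'}$ for some $c' \ge c$.

The composite $C_n^{c'} \to E \to C_n^c$ agrees on $B\Gamma_n$ with
the projection.  Since $C_n^c$ is aspherical and $\Gamma_n \to
\Gamma_n^{c'}$ is onto, the two maps are homotopic relative to
$B\Gamma_n$.  As $E \to C_n^c$ is a fibration, we may arrange that
they are equal.  This gives the extension over $\|C^{c'}\|_n$.
\end{proof}

Next we replace a simplicial nilpotent group by a discrete one.

\begin{Lem} \label{Ldiscrete}
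Let $\Pi$ be a simplicial group with a finite central series whose
factors are finitely generated free abelian in each degree, and let
$n \ge 2$.  Then there are a torsion-free locally nilpotent group
$G_0$ containing $\Pi_0$ and a map $e \colon BG_0 \to \|B\Pi\|_n$,
extending the inclusion of $B\Pi_0$ up to homotopy, such that the
following hold for every $\pi_0\Pi$-module $M$ and every $i < n$.
\begin{enumerate}[\normalfont (i)]
\item $e_* \colon H_i(G_0;M) \to H_i(\|B\Pi\|_n;M)$ is onto.
\item A class in $H_i(\Pi_0;M)$ which dies in $\|B\Pi\|_n$ also dies
in $G_0$.
\end{enumerate}
\end{Lem}
\begin{proof}
Put $Q = \Z^n$.  For a $\cT$-group $S$, let $\Poly(S)$ be the group
of polynomial maps $Q \to S$, with $Q$ acting by translation.  If $S$
is abelian, this is $\cO(Q) \otimes S$.  Choosing adapted Malcev
coordinates, we see that $\Poly$ preserves short exact sequences of
$\cT$-groups.  Hence $\Poly(S)$ has a finite central series whose
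factors are torsion-free locally nilpotent $Q$-modules.  So $\Poly(S)
\rtimes Q$ is torsion-free and hypercentral, and in particular it is
locally nilpotent.

Let $Y$ be the product of $n$ copies of the simplicial line with
vertex set $\Z$.  It is contractible of dimension $n$, and faces of
its nondegenerate simplices are nondegenerate.  The group $Q$ acts
freely, with finitely many orbits of nondegenerate simplices.  Let
$\Lambda_j = \Lambda_j(\Pi)$ be the group of simplicial maps $\phi
\colon Y \times \Delta^j \to \Pi$ such that $q \mapsto
\phi(y+q,\tau)$ is polynomial for every simplex $(y,\tau)$.  These
are the same as the equivariant simplicial maps $Y \times \Delta^j
\to \Poly(\Pi)$.  The group $Q$ acts on $\Lambda_j$ by translation,
and we put
\[
G_j = \Lambda_j \rtimes Q.
\]
This embeds in $\Poly(S) \rtimes Q$ for a finite product $S$ of
groups $\Pi_i$, so it is torsion-free and locally nilpotent.  The
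maps which are constant along $Y$ give an embedding of simplicial
groups $\Pi \to \Lambda$, and its image is fixed by $Q$.

First we show that $\Pi \to \Lambda$ is a weak equivalence.  If $\Pi$
is abelian, there is a spectral sequence from $H^s(Q; \cO(Q) \otimes
\pi_t\Pi)$ to $\pi_{t-s}\Lambda$, and the assertion follows from
Lemma \ref{Lacyclic}.  In general let $A$ be the last nontrivial term
of the central series.  The epimorphism $\Poly(\Pi) \to \Poly(\Pi/A)$
is a Kan fibration.  Hence $\Lambda(\Pi) \to \Lambda(\Pi/A)$ is a Kan
fibration with fiber $\Lambda(A)$.  By induction $\pi_0\Lambda(\Pi/A)
= \pi_0(\Pi/A)$, so this fibration is onto on $\pi_0$, and the five
lemma applies.  In particular $Q$ acts trivially on $\pi_0\Lambda =
\pi_0\Pi$.  We regard $M$ as a $G_j$-module on which $Q$ acts
trivially.

Next we show that all simplicial operators of $G_{\bullet}$ induce
isomorphisms on $H_i(-;M)$ for $i < n$.  It is enough to treat the
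split epimorphism $G_j \to G_0$ given by restriction to a vertex $v$
of $\Delta^j$.  Let $G_j^{\circ}$ be the kernel of $G_j \to
\pi_0\Pi$.  By universal coefficients and the Hochschild--Serre
spectral sequence, it suffices to show that
\begin{equation} \label{Ecirc}
H_i(G_j^{\circ};\Z) \cong H_i(G_0^{\circ};\Z) \quad\text{for } i<n.
\end{equation}

For a term or factor $\Pi'$ of the central series, let $D(\Pi')$ be
the group of elements of $\Lambda_j(\Pi')$ which are trivial on $Y
\times v$.  Thus $D(\Pi)$ is the kernel of $G_j^{\circ} \to
G_0^{\circ}$.  Sections of a Kan fibration extend from $(Y/Q) \times
v$ to $(Y/Q) \times \Delta^j$, so $D(\Pi') \to D(\Pi'/\Pi'')$ is onto
for successive terms $\Pi' \supseteq \Pi''$.  It follows that
$G_j^{\circ} \to G_0^{\circ}$ is a composite of epimorphisms
\[
\Lambda' \rtimes Q \longrightarrow \Lambda'' \rtimes Q
\]
whose kernels are central in $\Lambda'$ and have the form $D(A)$,
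with $A$ a factor of the central series.

By the Dold--Kan theorem, $D(A)$ is the group of equivariant maps
from the normalized chain complex of the pair $(Y \times \Delta^j, Y
\times v)$ to that of $\cO(Q) \otimes A$.  The former is a bounded
contractible complex of finitely generated free $\Z Q$-modules.  So
it is a finite sum of complexes of the form $L \xrightarrow{1} L$
with $L$ finitely generated projective.  Therefore $D(A)$ is a direct
summand of some $\cO(Q)^r$.  Also each $H_b(\Lambda'')$ is a locally
nilpotent $Q$-module, by Lemma \ref{Lstandard}(iii) applied to
finitely generated subgroups of $\Lambda'' \rtimes Q$.  Lemma
\ref{Lexterior} now shows that
\[
H_a\bigl(Q; H_b(\Lambda'') \otimes \ext^qD(A)\bigr) = 0
\quad\text{for } a \le n-2 \text{ and } q \ge 1.
\]
Hence $H_a(\Lambda'' \rtimes Q; H_q(D(A))) = 0$ in the same range,
and \eqref{Ecirc} follows.

Finally we construct $e$.  The space $S_j = B\Lambda_j \times_Q |Y|$
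is a model for $BG_j$, and the realization of $S_{\bullet}$ is $|S| =
|B\Lambda| \times_Q |Y|$.  By what we have just proved, $S_0 \to |S|$
is an isomorphism on $H_i(-;M)$ for $i<n$.  Evaluation $\Lambda
\times Y \to \Pi$ is $Q$-invariant and is a homomorphism in the first
variable, so it gives a map $\epsilon \colon |S| \to |B\Pi|$.  The
composite
\[
|B\Pi| \times |Y|/Q \longrightarrow |S|
\overset{\epsilon}{\longrightarrow} |B\Pi|
\]
is the projection.  Therefore the restriction of $\epsilon$ to $S_0$
is onto on $H_i(-;M)$.  This restriction is assembled from the
homomorphisms $\Lambda_0 \to \Pi_j$ given by evaluation at the
nondegenerate $j$-simplices of $Y$.  These are compatible with faces,
so the restriction factors through a map $e \colon S_0 \to
\|B\Pi\|_n$.  This proves (i).  The composite $B\Pi_0 \to S_0 \to
|S|$ factors through $|B\Pi|$, which proves (ii).
\end{proof}

Combining the last two lemmas gives the inductive step.

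\begin{Lem} \label{Lstep}
Let $X$ be a nilpotent complex with a local system $M$, let $H$ be a
$\cT$-group, and let $f \colon BH \to X$ be a map.  Let $w \in
H_i(X;M)$, and let $z \in H_i(H;f^*M)$ satisfy $f_*z = 0$.  Then $H$
embeds in a $\cT$-group $H'$, and $f$ extends up to homotopy to
$f' \colon BH' \to X$, in such a way that $w$ is in the image of
$f'_*$ and $z$ dies in $H'$.
\end{Lem}
\begin{proof}
Choose finite connected simplicial complexes $A \subseteq L$ with $A
\simeq BH$, and an extension of $f$ over $L$, such that $w$ comes
from $L$ and $z$ dies in $L$.  After collapsing maximal trees we may
regard $A$ and $L$ as reduced simplicial sets.  Let $\mathbb{G}A
\subseteq \mathbb{G}L$ be their Kan loop groups \cite[chapter
V]{goerssjardine}, so that $|B\mathbb{G}L| \simeq |L|$ naturally in
$L$.  In each degree $(\mathbb{G}L)_j = (\mathbb{G}A)_j * F_j$ with
$F_j$ finitely generated free.  Also $\mathbb{G}A \to
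\pi_0\mathbb{G}A = H$ is a weak equivalence.

Let $\Gamma$ be the pushout of $H \leftarrow \mathbb{G}A \to
\mathbb{G}L$, so that $\Gamma_j = H * F_j$.  The functor $B$ takes
this pushout to a homotopy pushout in each degree, and hence also
after realization.  Therefore $(|B\Gamma|, BH) \simeq (|L|,|A|)$.  We
obtain a map $|B\Gamma| \to X$ extending $f$.

Choose $n > i$ with $n \ge 2$.  Then $w$ comes from $\|B\Gamma\|_n$,
and $z$ dies there.  By Lemma \ref{Lskeleton}, the map $\|B\Gamma\|_n
\to X$ factors through a map $g \colon \|B\Pi\|_n \to X$, where $\Pi
= \Gamma^c$ for some $c$.  We take $c$ to be at least the class of
$H$, so that $H$ embeds in $\Pi_0$.  Now apply Lemma \ref{Ldiscrete}
to the local system $g^*M$.  It shows that $g \circ e \colon BG_0 \to
X$ extends $f$, that $w$ comes from $G_0$, and that $z$ dies in
$G_0$.  The same is then true for a sufficiently large finitely
generated subgroup $H'$ of $G_0$ containing $H$.
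\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $M = \Z[\pi_1X]$.  The groups $H_*(X;M)$ are countable, and so
are the groups $H_*(H;f^*M)$ for every $\cT$-group $H$ and every map
$f \colon BH \to X$.  Start with the trivial group and apply Lemma
\ref{Lstep} repeatedly, using a diagonal enumeration of the classes
to be treated.  We obtain $\cT$-groups $H_1 \subseteq H_2 \subseteq
\cdots$ and maps $f_k \colon BH_k \to X$, together with homotopies
from $f_k$ to the restriction of $f_{k+1}$.  Every class in
$H_*(X;M)$ is in the image of some $f_{k*}$, and every class in the
kernel of some $f_{k*}$ dies at a later stage.

Let $G$ be the union of the $H_k$.  The telescope of the $BH_k$ is a
model for $BG$, and the $f_k$ give a map $BG \to X$.  This map is an
isomorphism on homology with coefficients in $M$, so it is acyclic.
\end{proof}

\section{Proof of Theorem \ref{T2}} \label{ST2}

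We shall use Theorem \ref{Tloop}, which is proved in the appendix
from the results of Section \ref{Srequired} alone.

\begin{proof}[Proof of Theorem \ref{T2}]
Let $Z$ be nilpotent and let a map $B\Gamma \to Z$ be given.  By
Lemma \ref{Lgood}(i),
\begin{equation} \label{Erelative}
\varinjlim H^*(BP,B\Gamma;A) = 0
\end{equation}
for every nilpotent module $A$.  Put $k = 10$, and let $\bar Z$ be
the Postnikov section of $Z$ through degree $k+2$.  By Lemma
\ref{Lstandard}(i), there are finitely many successive obstructions
to extending $B\Gamma \to \bar Z$ over some $BP$.  Each of them dies
by \eqref{Erelative}.  So the extension exists over $BN$ for some $N
\in \cC$, which we now fix.  Let $B$ be as in Section
\ref{Srequired}, and let $d = \dim B$.

Let $E \to B$ be the pullback of the fibration $Z \to \bar Z$.  Its
fiber $V$ is $(k+2)$-connected, and the groups $\pi_jV$ are nilpotent
$N$-modules.  We are given a map $s \colon B_{\Gamma} \to E$ over
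$B$.  For $P$ deeper than $N$, let $C_P$ be the mapping cylinder of
$U_{\Gamma} \to U_P$, and put $Y_P = \tilde B \times_N C_P$.  This is
a model for $BP$ which contains $B_{\Gamma}$.  It suffices to extend
$s$ over some $Y_P$.

Let $Y_P^p$ be the union of $B_{\Gamma}$ and the inverse image of
$B^{(p)}$.  Then $Y_P^p$ is obtained from $Y_P^{p-1}$ by attaching
finitely many copies of $(\Delta^p,\partial\Delta^p) \times
(C_P,U_{\Gamma})$.  Since $H$ embeds in $N$, the kernel of $\Gamma
\to N$ is free by the Kurosh subgroup theorem.  So $U_{\Gamma}$ is
homotopy equivalent to a graph.  Also $C_N$ is contractible.  Hence
the pair $(Y_N^k,B_{\Gamma})$ has no cohomology, with any local
coefficients, in degrees above $k+2$.  Therefore $s$ extends over
$Y_N^k$.  We pull this extension back to each $Y_P^k$.

Let $E \to E' \to B$ be the fiberwise Postnikov section through
degree $d+1$.  We first extend the composite $Y_P^k \to E'$ over
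$Y_P$, for suitable $P$.  There are finitely many successive
obstructions, and they lie in the groups $H^{j+1}(Y_P,Y_P^k;\pi_jV)$
with $j \ge k+3$.  Consider the exact sequence
\[
H^j(Y_P^k,B_{\Gamma};\pi_jV) \longrightarrow
H^{j+1}(Y_P,Y_P^k;\pi_jV) \longrightarrow
H^{j+1}(Y_P,B_{\Gamma};\pi_jV).
\]
The right hand term has direct limit zero by \eqref{Erelative}.  The
left hand term is built from finitely many groups
$H^{j-p}(C_P,U_{\Gamma};\pi_jV)$ with $p \le k$.  Since $j-p \ge 3$,
these are the groups $H^{j-p}(K_P;\pi_jV)$, and they have direct
limit zero by Lemma \ref{Lgood}(ii).  So all the obstructions die,
and we obtain an extension $s' \colon Y_P \to E'$.

It remains to extend $s$ as a lift of $s'$.  Suppose that this has
been done over $Y_P^{p-1}$, where $k < p \le d$.  Let $\sigma$ be a
$p$-simplex of $B$ with a vertex $v$.  The obstruction over $\sigma$
lies in $\pi_{p-1}$ of the space of lifts of $s'$ over $v \times C_P$
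which agree with $s$ on $v \times U_{\Gamma}$, based at $s$.  Over
$v$, both $s$ and $s'$ factor through the contractible space $C_N$.
So this space of lifts is equivalent, naturally in $P$, to
\[
\Map_*(C_P/U_{\Gamma},W),
\]
with $s$ corresponding to the constant map.  Here $W$ is the fiber of
$E \to E'$, which is $(d+1)$-connected.

Since $U_{\Gamma}$ is equivalent to a graph, $\pi_p
\Map(U_{\Gamma},W) = 0$.  Hence the group containing the obstruction
embeds in $\pi_{p-1}\Map(BK_P,W)$.  Every element of the latter group
vanishes on the $1$-skeleton of $BK_P$, again because $W$ is
$(d+1)$-connected.  As $p-1 \ge 10$, Theorem \ref{Tloop} shows that
the obstruction dies on a cover of $K_P$.  By Lemma \ref{Lgood}(iii)
it dies for a deeper $P$.  There are only finitely many simplices, so
$s$ extends over $Y_P^p$ for suitable $P$.  The case $p = d$ is the
theorem.
\end{proof}

\section{Application to homology groups and $K$-groups}
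\label{Sapplication}

We now apply Theorem \ref{T1} to some particular spaces.

\begin{Cor} \label{Chomology}
Let $A_2, A_3, \dots$ be countable abelian groups.  Then there is a
countable perfect torsion-free locally nilpotent group $G$ with
$H_i(G;\Z) \cong A_i$ for all $i \ge 2$.
\end{Cor}
\begin{proof}
Take $X$ to be the wedge of the Moore spaces $M(A_i,i)$.
\end{proof}

\begin{Cor} \label{CKtheory}
Let $A_0$ and $A_1$ be countable abelian groups.  Then there is a
countable torsion-free locally nilpotent group $G$ with
$K_0(C^*G) \cong \Z \oplus A_0$ and $K_1(C^*G) \cong A_1$.
\end{Cor}
\begin{proof}
Take $X = M(A_0,2) \vee M(A_1,3)$.  For a countable torsion-free
amenable group $G$, the assembly map $K_*(BG) \to K_*(C^*G)$ is an
isomorphism \cite{higsonkasparov}.  Also $K_*(BG) \cong K_*(X)$,
because $BG \to X$ is an integral homology isomorphism.
\end{proof}

\begin{Cor} \label{Cnilmanifold}
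Let $X$ be a simply connected complex and let $h_*$ be a homology
theory represented by a spectrum.  Then every element of $h_*(X)$ is
in the image of $h_*(L)$ for some map from a closed nilmanifold $L$
to $X$.
\end{Cor}
\begin{proof}
We may assume that the $1$-skeleton of $X$ is a point.  The element
then comes from a finite simply connected subcomplex, and we apply
Theorem \ref{T1} to this subcomplex.  The group $h_*(BG)$ is the
direct limit of the groups $h_*(BH)$ over the finitely generated
subgroups $H$ of $G$.
\end{proof}

\begin{Rem}
Suppose that $X$ is simply connected and not contractible.  Then the
group $G$ of Theorem \ref{T1} is perfect and nontrivial, so it is
neither nilpotent nor finitely generated.  If $X$ is also finite
dimensional, one cannot use a locally finite group instead.  Indeed
by Miller's theorem \cite{miller}, every map from the classifying
space of a locally finite group to $X$ is null-homotopic.
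\end{Rem}

\section{Appendix} \label{Sappendix}

Mapping spaces in this section are based at the constant map.  Our
aim is the following.

\begin{Thm} \label{Tloop}
Let $N$ be a $\cT$-group, let $W$ be a pointed space, and let $m \ge
10$.  Suppose that $x \in \pi_m\Map(BN,W)$ vanishes on the
$1$-skeleton of $BN$.  Then $x$ dies in $\pi_m\Map(BP,W)$ for some
cover $P$ of $N$.
\end{Thm}

\begin{Not}
For $\alpha \in \pi_jZ$ with $j \ge 3$, let $\eta\alpha \in
\pi_{j+1}Z$ be the composite of $\alpha$ with the suspended Hopf map.
This operation is additive and natural.  It satisfies $2\eta = 0$ and
$\eta^4 = 0$, because $\eta^3 \in \pi_6S^3$ is divisible by two
\cite[chapter V]{toda}.  If $\eta$ acts on a graded group $A_*$, then
$A_t/\eta^r$ means $A_t/\eta^rA_{t-r}$.
\end{Not}

Let $\mu \colon S^1 \times S^1 \to S^1$ be addition.  For $j \ge 2$
the class $\Sigma^j\mu - \Sigma^j\pr_1 - \Sigma^j\pr_2$ vanishes on
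$\Sigma^j(S^1 \vee S^1)$, so it comes from $\pi_{j+2}S^{j+1}$.  Hence
for maps $\theta,\theta'$ from a space to $S^1$,
\begin{equation} \label{Eaddition}
\Sigma^j(\theta+\theta') = \Sigma^j\theta + \Sigma^j\theta' +
\varepsilon\, \eta \circ \Sigma^j(\theta \wedge \theta'),
\end{equation}
where $\varepsilon$ is a universal element of $\Z/2$ whose value we
do not need.  We begin with the case of a torus.

\begin{Lem} \label{Ltorus}
Let $T = BM$ be a torus, with the standard cell structure.  Then
there is a cover $K$ of $M$ such that $\Sigma^2BK \to
\Sigma^2(T/T^{(1)})$ is null-homotopic.
\end{Lem}
\begin{proof}
First let $M = \Z^2$, so that $T/T^{(1)} = S^2$.  Let $\sigma$ be the
shift on $\cO(\Z)$.  Let $T_r$ be the torus whose character group
consists of the polynomials in $\cO(\Z)$ of degree less than $r$.
Then $\sigma$ acts unipotently on $T_r$, and it acts on the abelian
group $\mathcal{A} = \varinjlim_r [\Sigma^3T_r,S^4]$.  For $\theta_1,
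\dots, \theta_q \in \cO(\Z)$, regarded as maps $T_r \to S^1$, put
\[
\langle \theta_1, \dots, \theta_q \rangle = \eta^{q-1} \circ
\Sigma^3(\theta_1 \wedge \dots \wedge \theta_q) \in \mathcal{A}.
\]
Let $\mathcal{A}_q$ be the subgroup generated by the symbols of
length at least $q$.  Then $\mathcal{A}_5 = 0$.

By \eqref{Eaddition}, a symbol of length $q$ is multilinear modulo
$\mathcal{A}_{q+1}$.  It vanishes if two entries agree, since the
diagonal $S^1 \to S^1 \wedge S^1$ is null-homotopic.  It is killed by
$2$ if $q \ge 2$.  So $\mathcal{A}_q/\mathcal{A}_{q+1}$ is an
equivariant quotient of $\cO(\Z)$ if $q = 1$, and of $\F_2 \otimes
\ext^q\cO(\Z)$ if $q \ge 2$.  By Lemmas \ref{Lacyclic} and
\ref{Lexterior}(i), $\sigma - 1$ is onto on each of these modules.
Hence it is onto on $\mathcal{A}_1$.

Let $\theta \in \cO(\Z)$ be the constant function $1$.  Choose $r$
such that $\Sigma^3\theta$ lies in $(\sigma-1)[\Sigma^3T_r,S^4]$.
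The mapping torus of $\sigma$ on $T_r$ is $BK$ for a $\cT$-group $K$.
The invariant character $\theta$ and the projection to the base
circle make $K$ a cover of $\Z^2$.  The resulting map to $S^2$ is
\[
BK \longrightarrow BK/T_r = \Sigma(T_{r+})
\overset{\Sigma\theta}{\longrightarrow} S^2.
\]
Its double suspension is null-homotopic, by the Puppe sequence of
$T_r \subseteq BK$.

In general let $\theta_1, \dots, \theta_r$ be the coordinates of $T$.
Pull the cover just constructed back along each pair of coordinates,
and let $K$ be the fiber product of these covers of $M$.  For $I
\subseteq \{1,\dots,r\}$, let $\theta_I$ be the smash product of the
$\theta_i$ with $i \in I$.  The sum of the maps $\Sigma^2\theta_I$
with $|I| \ge 2$ is a homology isomorphism, hence an equivalence,
from $\Sigma^2(T/T^{(1)})$ to a wedge of spheres.  Each of these maps
becomes null-homotopic on $\Sigma^2BK$.
\end{proof}

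Now fix $N$, and let $B$ and $U_P$ be as in Section \ref{Srequired}.
For a pointed $N$-space $Z$, let $Z^{hN}$ be the space of equivariant
maps $\tilde B \to Z$.  Let $Z^{[s,s']}$ be the space of equivariant
maps $\tilde B^{(s')} \to Z$ which are trivial on $\tilde B^{(s-1)}$.
Then $\pi_iZ^{[s,s]} = C^s(B;\pi_{i+s}Z)$, and the skeleta give a
spectral sequence
\[
E_2^{s,t} = H^s(N;\pi_tZ) \Longrightarrow \pi_{t-s}Z^{hN}, \qquad
d_2 \colon E_2^{s,t} \longrightarrow E_2^{s+2,t+1}.
\]
We use it only in total degrees $t-s \ge m-1$, where it is a spectral
sequence of abelian groups.  An element $x \in \pi_mZ^{hN}$ has
\emph{filtration} $p$ if it vanishes over $B^{(p-1)}$.  A
\emph{leading term} of $x$ is then a permanent cycle in $E_2^{p,m+p}$
which represents the class of $x$ in $E_{\infty}^{p,m+p}$.  If zero
is a leading term, then $x$ has filtration $p+1$.  For a cover $P$ of
$N$ put $Z^P = \Map(U_P,Z)$.  The constant maps give an equivariant
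map $Z \to Z^P$.

The next lemma shows that a cover makes the leading term more
divisible by $\eta$.

\begin{Lem} \label{Leta}
Let $Z$ be a pointed $N$-space whose higher homotopy groups are
nilpotent $N$-modules.  Let $m \ge 10$, $p \ge 2$, $0 \le r \le 3$
and $t = m+p$.  Suppose that $x \in \pi_mZ^{hN}$ has filtration $p$,
and has a leading term $a$ which dies in $H^p(N;\pi_tZ/\eta^r)$.
Then for some cover $P$, the image of $x$ in $\pi_m(Z^P)^{hN}$ has a
leading term which dies in $H^p(N;\pi_tZ^P/\eta^{r+1})$.
\end{Lem}
\begin{proof}
Choose a finitely generated free group $F$ mapping onto $N$, and
apply Section \ref{Srequired} with $\Gamma = F$.  Let $P$ range over
the members of $\cC$ deeper than $N$.  Put
\[
A_j = \pi_jZ, \qquad \bar A_j = \varinjlim \pi_jZ^P, \qquad
\mathcal{H}(A) = \varinjlim \Hom(K_P,A).
\]
The direct limit of the spectral sequences for the $Z^P$ has
$E_2^{s,j} = H^s(N;\bar A_j)$.  It is enough to find the required
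leading term in this limit.

If $A$ is a nilpotent $N$-module, Lemma \ref{Lgood} shows that the
limit of the Hochschild--Serre spectral sequences for $K_P \lhd P$
has only two rows and converges to $H^*(F;A)$.  So its differential
\begin{equation} \label{Etau}
\tau \colon H^s(N;\mathcal{H}(A)) \longrightarrow H^{s+2}(N;A)
\end{equation}
is onto for $s \ge 0$ and injective for $s \ge 1$.

We first split the modules $\bar A_j$ for $j \ge 3$.  Restriction to
a point of $U_P$ gives $\lambda_0 \colon \pi_jZ^P \to A_j$, which is
split by the constant maps.  Subtracting the constant part and
restricting to loops in $U_P$ gives $\lambda_1 \colon \pi_jZ^P \to
\Hom(K_P,A_{j+1})$.  Both maps commute with $N$ and with $\eta$, and
their common kernel consists of the classes which vanish on the
$1$-skeleton.

Call $P$ \emph{toral} if $K_P$ is abelian, so that $U_P$ is
equivalent to a torus $T$.  Since $\Sigma T^{(1)}$ is a retract of
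$\Sigma T$, the map $(\lambda_0,\lambda_1)$ is then onto, with kernel
\[
I_j = \pi_j\Map_*(T/T^{(1)},Z).
\]
By Lemmas \ref{Ltorus} and \ref{Lgood}(iii), there is a deeper $P'$
such that
\begin{equation} \label{Enull}
\Sigma^2U_{P'} \longrightarrow \Sigma^2(T/T^{(1)})
\quad\text{is null-homotopic.}
\end{equation}
The kernel of $\pi_jZ^P \to \pi_jZ^{P'}$ is then exactly $I_j$,
because $K_{P'} \to K_P$ is onto.  The toral $P$ form a directed set,
and by Lemma \ref{Lgood}(iv) every element of $\mathcal{H}(A)$ comes
from one of them.  Hence the classes which come from toral $P$ form a
submodule $L_j$ of $\bar A_j$, and $(\lambda_0,\lambda_1)$ maps $L_j$
isomorphically onto $A_j \oplus \mathcal{H}(A_{j+1})$.  If $\bar
A'_j$ is the kernel of $(\lambda_0,\lambda_1)$, we obtain a splitting
\[
\bar A_j = L_j \oplus \bar A'_j
\]
which is compatible with $N$ and with $\eta$.

Next we identify one component of $d_2$.  If $y \in H^s(N;\bar A_j)$
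and $\lambda_0y = 0$, then
\begin{equation} \label{Ed2}
\lambda_0d_2y = \pm\tau\lambda_1y.
\end{equation}
To see this, let $Z'$ be the $j$-connected cover of $Z$.  The kernel
of $\lambda_0$ on $\pi_jZ^P$ is $\pi_j(Z')^P$, so $y$ comes from the
spectral sequence for $Z'$.  Now use naturality for the equivariant
map $Z' \to K(A_{j+1},j+1)$.  For the target of this map, our
spectral sequence is the Serre spectral sequence of $B_P \to B$ with
coefficients in $A_{j+1}$, and \eqref{Ed2} follows.

Put $D = \eta^rA_{t-r}$.  By hypothesis $a$ comes from $H^p(N;D)$.
Regard $\mathcal{H}(D) \subseteq \mathcal{H}(A_t)$ as a submodule of
$L_{t-1}$.  By \eqref{Etau} and \eqref{Ed2}, there is a class $b \in
H^{p-2}(N;\mathcal{H}(D))$ with $\lambda_0d_2b = a$.  Then $y = a -
d_2b$ is a leading term of $x$ in the limit, and $\lambda_0y = 0$.
Since $d_2y = 0$, formula \eqref{Ed2} gives $\tau\lambda_1y = 0$, and
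so $\lambda_1y = 0$.  Thus $y$ lies in the summand $H^p(N;\bar
A'_t)$, whereas $a$ lies in $H^p(N;L_t)$.  It therefore remains to
prove that
\begin{equation} \label{Eclaim}
d_2b \text{ dies in } H^p\bigl(N;(\bar A_t/L_t)/\eta^{r+1}\bigr).
\end{equation}

Choose a toral $P$ such that $b$ is represented by a cocycle $\beta
\in C^{p-2}(B;\Hom(K_P,D))$.  For $\theta \in H^1(T;\Z)$ and $\alpha
\in D$, put $\theta^*\alpha = \alpha \circ \Sigma^{t-1}\theta \in
\pi_{t-1}Z^P$.  This is additive in $\alpha$.  By \eqref{Eaddition},
its failure to be additive in $\theta$ is a multiple of
\[
\alpha \circ \eta \circ \Sigma^{t-1}(\theta \wedge \theta') =
\eta\bigl(\alpha \circ \Sigma^{t-2}(\theta \wedge \theta')\bigr).
\]
Since $\alpha$ is divisible by $\eta^r$, this element lies in
$\eta^{r+1}I_{t-r-2}$.  Let $J$ be the $N$-submodule of
$\pi_{t-1}Z^P$ spanned by $\eta^{r+1}I_{t-r-2}$ and all the
$\theta^*\alpha$.  It follows that $\lambda_1$ induces an isomorphism
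\[
J/\eta^{r+1}I_{t-r-2} \cong H^1(T;\Z) \otimes D = \Hom(K_P,D).
\]
Lift $\beta$ to a cochain $\tilde\beta$ with values in $J$.  Then $c
= \delta\tilde\beta$ has values in $\eta^{r+1}I_{t-r-2}$.

Now choose $P'$ satisfying \eqref{Enull}.  Let $\Phi$ be the homotopy
fiber of $Z^P \to Z^{P'}$, and let $C_j$ be the cokernel of $\pi_jZ^P
\to \pi_jZ^{P'}$.  We have exact sequences of $N$-modules
\[
0 \longrightarrow C_{j+1} \longrightarrow \pi_j\Phi \longrightarrow
I_j \longrightarrow 0.
\]
The null-homotopy in \eqref{Enull} lifts the map
$\Omega^2\Map_*(T/T^{(1)},Z) \to \Omega^2Z^P$ to $\Omega^2\Phi$.  So
for $j \ge 5$ these sequences have splittings which commute with
$\eta$, although they need not commute with $N$.  Since $t-r-2 \ge
5$, we deduce that
\begin{equation} \label{Epure}
0 \longrightarrow C_t/\eta^{r+1} \longrightarrow
\pi_{t-1}\Phi/\eta^{r+1} \longrightarrow I_{t-1}/\eta^{r+1}
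\longrightarrow 0
\end{equation}
is an exact sequence of $N$-modules.

We finish with the usual comparison of two boundary maps.  Regard
$\tilde\beta$ as an element of $\pi_{m+1}(Z^P)^{[p-2,p-2]}$, and let
$\xi \in \pi_m(Z^P)^{[p-1,p]}$ be its boundary.  The restriction of
$\xi$ to the $(p-1)$-skeleton is $c$, which dies in $Z^{P'}$.  Hence
$\xi$ lifts to the homotopy fiber $\Psi$ of
\[
(Z^P)^{[p-1,p]} \longrightarrow (Z^{P'})^{[p-1,p-1]}.
\]
There is a fibration sequence
\[
\Phi^{[p,p]} \longrightarrow \Psi \longrightarrow
\Phi^{[p-1,p-1]} \times (Z^{P'})^{[p,p]}.
\]
Let $(\tilde c,z)$ be the image of the lift of $\xi$ in $\pi_m$ of
the product.  Then $\tilde c \in C^{p-1}(B;\pi_{t-1}\Phi)$ lifts $c$.
Also $z \in C^p(B;\pi_tZ^{P'})$ represents $d_2b$, by the definition
of $d_2$.

Up to sign, the boundary map of this fibration sequence is $\delta$
on the first factor, and is induced by $\pi_tZ^{P'} \to C_t \subseteq
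\pi_{t-1}\Phi$ on the second.  It kills $(\tilde c,z)$, so the image
of $z$ in $C^p(B;C_t)$ is $\pm\delta\tilde c$.  Now $c$ vanishes
modulo $\eta^{r+1}$.  By \eqref{Epure}, the reduction of $\tilde c$
therefore has values in $C_t/\eta^{r+1}$.  Thus $z$ becomes a
coboundary with coefficients in $C_t/\eta^{r+1}$.  Since $C_*$ maps
to $\bar A_*/L_*$ compatibly with $\eta$, this proves \eqref{Eclaim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tloop}]
Give $W$ the trivial action of $N$.  For every cover $P$ we have
$(W^P)^{hN} = \Map(B_P,W)$.  The higher homotopy groups of $W^P$ are
nilpotent $N$-modules.  Indeed each has a finite filtration by
subquotients of cohomology groups of the kernel of $P \to N$, so
Lemma \ref{Lstandard}(iii) applies.  Moreover $(W^P)^{P'}$ is
equivalent to $W^{P \times_N P'}$.  Hence Lemma \ref{Leta} can be
applied repeatedly.

By hypothesis $x$ has filtration $2$.  Suppose that it has filtration
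$p \ge 2$ on some cover.  The hypothesis of Lemma \ref{Leta} on the
leading term is vacuous for $r = 0$, and we apply the lemma with $r =
0,1,2,3$ in turn.  Since $\eta^4 = 0$, we arrive at a cover on which
zero is a leading term.  So $x$ has filtration $p+1$ there.  The base
$B$ does not change during this process, so after finitely many steps
the filtration exceeds $\dim B$.  Then $x$ has died, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{barrattpriddy}
M.~Barratt and S.~Priddy, \emph{On the homology of non-connected
monoids and their associated groups}, Comment. Math. Helv.
\textbf{47} (1972), 1--14.

\bibitem{bdh}
G.~Baumslag, E.~Dyer, and A.~Heller, \emph{The topology of discrete
groups}, J. Pure Appl. Algebra \textbf{16} (1980), 1--47.

\bibitem{berrick}
A.~J. Berrick, \emph{Two functors from abelian groups to perfect
groups}, J. Pure Appl. Algebra \textbf{44} (1987), 35--43.

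\bibitem{chs}
J.~Curda, S.~Hua, and R.~Slutsky, \emph{$C^*$-algebras constructed
using acyclic groups}, preprint, 2026, arXiv:2611.21817.

\bibitem{curtis}
E.~B. Curtis, \emph{Some relations between homotopy and homology},
Ann. of Math. (2) \textbf{82} (1965), 386--413.

\bibitem{goerssjardine}
P.~G. Goerss and J.~F. Jardine, \emph{Simplicial homotopy theory},
Birkh\"auser, Basel, 1999.

\bibitem{hall}
P.~Hall, \emph{The Edmonton notes on nilpotent groups}, Queen Mary
College Mathematics Notes, London, 1969.

\bibitem{hausmann}
J.-C. Hausmann, \emph{Every finite complex has the homology of a
duality group}, Math. Ann. \textbf{275} (1986), 327--336.

\bibitem{hausmannhusemoller}
J.-C. Hausmann and D.~Husemoller, \emph{Acyclic maps}, Enseign. Math.
(2) \textbf{25} (1979), 53--75.

\bibitem{higsonkasparov}
N.~Higson and G.~Kasparov, \emph{$E$-theory and $KK$-theory for
groups which act properly and isometrically on Hilbert space},
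Invent. Math. \textbf{144} (2001), 23--74.

\bibitem{hmr}
P.~Hilton, G.~Mislin, and J.~Roitberg, \emph{Localization of
nilpotent groups and spaces}, North-Holland, Amsterdam, 1975.

\bibitem{kanthurston}
D.~M. Kan and W.~P. Thurston, \emph{Every connected space has the
homology of a $K(\pi,1)$}, Topology \textbf{15} (1976), 253--258.

\bibitem{krasnerkaloujnine}
M.~Krasner and L.~Kaloujnine, \emph{Produit complet des groupes de
permutations et probl\`eme d'extension de groupes. III}, Acta Sci.
Math. (Szeged) \textbf{14} (1951), 69--82.

\bibitem{leary}
I.~J. Leary, \emph{A metric Kan--Thurston theorem}, J. Topol.
\textbf{6} (2013), 251--284.

\bibitem{maunder}
C.~R.~F. Maunder, \emph{A short proof of a theorem of Kan and
Thurston}, Bull. London Math. Soc. \textbf{13} (1981), 325--327.

\bibitem{mayponto}
J.~P. May and K.~Ponto, \emph{More concise algebraic topology},
University of Chicago Press, Chicago, 2012.

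\bibitem{miller}
H.~Miller, \emph{The Sullivan conjecture on maps from classifying
spaces}, Ann. of Math. (2) \textbf{120} (1984), 39--87.

\bibitem{quillen}
D.~Quillen, \emph{On the cohomology and $K$-theory of the general
linear groups over a finite field}, Ann. of Math. (2) \textbf{96}
(1972), 552--586.

\bibitem{segal}
G.~Segal, \emph{Categories and cohomology theories}, Topology
\textbf{13} (1974), 293--312.

\bibitem{serre}
J.-P. Serre, \emph{Galois cohomology}, Springer-Verlag, Berlin, 1997.

\bibitem{toda}
H.~Toda, \emph{Composition methods in homotopy groups of spheres},
Ann. of Math. Studies, no.~49, Princeton University Press, Princeton,
1962.

\end{thebibliography}

\end{document}
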